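\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref,fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\hO}{\widehat{\Omega}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\trel}{t_{\textsc{rel}}}
\newcommand{\thit}{t_{\textsc{hit}}}
\newcommand{\dist}{\mathfrak{d}}

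\title{Relaxation and mixing of the condensing zero-range process\\ on arbitrary networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the zero-range process with rates $r(k)=1+b/k+O(k^{-2})$, for any $b>2$ and any supercritical density, as the number $n$ of sites diverges. We find the exact asymptotics of its spectral gap on every network, with no assumption on the geometry. The gap is that of a single walker which jumps between any two sites at a rate equal to their effective conductance, times an explicit factor. In particular, the relaxation time is always of order $n^{b-1}\thit$, where $\thit$ is the maximal hitting time of one particle, and the mixing time exceeds it by at most a logarithmic factor. On every vertex-transitive graph, we also obtain the whole worst-case total-variation profile, which shows that there is no cutoff. The proofs combine a Hardy inequality for the highest site, a forward-backward martingale decomposition, and the triangle inequality for effective resistances.
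\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Model}

In Spitzer's \emph{zero-range process} \cite{Spitzer}, $m$ identical particles move on the sites $[n]=\{1,\ldots,n\}$ and interact only when they share a site. A site holding $k\ge1$ particles emits one at rate $r(k)>0$, and the destination is drawn from an irreducible symmetric stochastic matrix $P$. Diagonal entries are allowed, so every connected network is of this form after a change of time unit. With $r(0)=0$ and $(\delta_i)$ the canonical basis of $\R^n$, the resulting chain $\bX=(X(t)\colon t\ge0)$ has generator
\[
(\cL f)(x)=\sum_{i,j}r(x_i)P(i,j)\left(f(x+\delta_j-\delta_i)-f(x)\right)
\qquad\text{on}\qquad
\Omega:=\Big\{x\in\Z_+^n\colon\sum_i x_i=m\Big\}.
\]
It is reversible for the law $\pi(x)\propto\prod_i(r(1)\cdots r(x_i))^{-1}$, which does not depend on $P$. We are interested in the \emph{relaxation time} $\trel(\bX)$, that is, the inverse of the spectral gap of $-\cL$, and in the worst-case distance to equilibrium and \emph{mixing times}
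\[
\dist_\bX(t):=\max_{x\in\Omega}\|\PP_x(X(t)\in\cdot)-\pi\|_{\textsc{tv}},\qquad
\tmix(\varepsilon):=\min\{t\ge0\colon\dist_\bX(t)\le\varepsilon\}.
\]

A recurring aim is to express such quantities in terms of one particle. The model result is the theorem of Caputo, Liggett and Richthammer \cite{CLR}, by which the exclusion process on any network has the spectral gap of the random walk; see \cite{HKS} for recent progress on its mixing time. For the zero-range process, Hermon and Salez \cite{HSgap} showed that the gap is at least that of $P$ times that of the mean-field model $P\equiv1/n$. Together with the estimate of Morris \cite{Morris}, this gives the correct order of magnitude for constant rates.

For the mean-field model with bounded non-decreasing rates, Hermon and Salez \cite{HS} also found the mixing time and proved cutoff, extending \cite{MS}; see \cite{Tran} for unbounded rates. There, macroscopic piles of particles dissolve, and the system is mixed as soon as they are gone. The present paper deals with the \emph{condensing} case, in which a macroscopic pile survives at equilibrium. Monotone couplings are then unavailable, and the answer turns out to be of a different nature.

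\subsection{Main results}

Throughout the paper, the rate function is fixed and satisfies, for some $b>2$,
\begin{equation}\label{rates}
r(k)=1+\frac bk+O(k^{-2}).
\end{equation}
We can thus define a probability law $\nu$ on $\Z_+$, a constant $c_\nu>0$ and a \emph{critical density} $\rho_c$ by
\[
\nu(k)=\frac{\nu(0)}{r(1)\cdots r(k)}=c_\nu k^{-b}\left(1+O(k^{-1})\right),\qquad\rho_c:=\sum_kk\nu(k)<\infty.
\]
We work in the supercritical regime
\begin{equation}\label{regime}
n\to\infty,\qquad\frac mn\to\rho\in(\rho_c,\infty),
\end{equation}
and the matrix $P$ may depend on $n$ in an arbitrary way. Under $\pi$, the excess mass $D:=m-\rho_cn$ gathers on a single site, called the \emph{condensate} \cite{Evans,JMP,GSS,AL}.

Let $R_{ij}$ be the effective resistance between $i$ and $j$ in the network with conductances $P$, and set $R:=\max_{i,j}R_{ij}$. By the commute time identity, the maximal expected hitting time $\thit$ of $P$ lies between $nR/2$ and $nR$. Define
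\begin{equation}\label{theta}
I_b:=\int_0^1z^b(1-z)^b\dd z,\qquad\theta:=\frac{c_\nu}{I_bD^{b+1}},\qquad\tau:=\frac R{n\theta}\asymp n^{b-1}\thit.
\end{equation}
The \emph{capacity walk} $\bY$ is the Markov chain on $[n]$ that jumps from $i$ to every $j\ne i$ at rate $\theta/R_{ij}$. Our main result identifies the relaxation time of the particle system with that of this walk.

\begin{theorem}[Relaxation time on any network]\label{th:gap}
For every sequence of networks,
\[
\frac{\trel(\bX)}{\trel(\bY)}\xrightarrow[n\to\infty]{}1.
\]
Moreover, $c\tau\le\trel(\bY)\le\tau$ for a universal constant $c>0$.
\end{theorem}

No symmetry or regularity is assumed, and the conductances may live on arbitrarily many different scales. The relevant one-particle parameter is the hitting time, and not the spectral gap. On tori of dimension $d\ge3$, for instance, the relaxation time is of order $n^b$, whereas comparison with the mean-field model only gives the upper bound $n^{b+2/d}$. The proof also locates the mixing time up to a factor $\ln n$, where the general spectral bound would lose a factor $n$.

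\begin{corollary}[Mixing time on any network]\label{co:mix}
For every sequence of networks and fixed $\varepsilon\in(0,1)$, we have $\trel(\bX)\asymp n^{b-1}\thit$ and
\[
\trel(\bX)\ln\frac1{2\varepsilon}\le\tmix(\varepsilon)\le\left(\frac12+o(1)\right)\trel(\bX)\ln n.
\]
\end{corollary}

We do not know whether the logarithm can be removed in this generality. On transitive graphs it can, and the entire convergence to equilibrium is that of the capacity walk.

\begin{theorem}[Total-variation profile]\label{th:profile}
Let $P$ be the simple random walk on a connected vertex-transitive graph with $n$ vertices and arbitrary degree. Then
\[
\sup_{t\ge0}\left|\dist_\bX(t)-\dist_\bY(t)\right|\xrightarrow[n\to\infty]{}0.
\]
\end{theorem}

All the rates of $\bY$ are at least $1/(n\tau)$, so $\dist_\bY(t)\le e^{-t/\tau}$. In the setting of Theorem \ref{th:profile}, the ratio $\tmix(\varepsilon)/\tau$ therefore lies asymptotically between $c\ln\frac1{2\varepsilon}$ and $\ln\frac1\varepsilon$, and \emph{there is no cutoff}. If in addition $\sum_{j\ne i}(R/R_{ij}-1)=o(n)$, then $\bY$ can be coupled over times $O(\tau)$ with the walk whose rates all equal $1/(n\tau)$, and we get
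\[
\trel(\bX)\sim\tau,\qquad\tmix(\varepsilon)\sim\frac{I_b}{c_\nu}(\rho-\rho_c)^{b+1}\,n^bR\,\ln\frac1\varepsilon.
\]
This covers the complete graph and the hypercube ($R\to2$), the two-dimensional torus ($R\sim\frac2\pi\ln n$), and tori of dimension $d\ge3$ ($R$ tends to twice the Green function of $\Z^d$ at the origin).

For $r(k)=1+b/k$, the quantity $1/(n\theta)$ is the time that Godr\`eche and Luck \cite{GL} derived from a heuristic one-site approximation. Their simulations on the complete graph gave a relaxation time about twice as large. Theorem \ref{th:gap} proves this, and identifies the missing factor as the resistance $R$.

The capacity walk was discovered by Beltr\'an and Landim \cite{BL}, who showed that it describes the motion of the condensate when the network is \emph{fixed} and $m\to\infty$. In that setting, see \cite{Landim,Seo} for non-reversible jumps and \cite{BCL} for the formation of the condensate; a regime of diverging density is studied in \cite{BN}. In the regime (\ref{regime}), the closest work is that of Armend\'ariz, Grosskinsky and Loulakis \cite{AGL}. They obtained the scaling limit of the position of the condensate on the cycle, for $b>20$ and condensed initial states. These papers do not determine the spectral gap or the mixing time in the regime (\ref{regime}), which requires a control of the whole state space.

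\subsection{Proof outline}

There are two time-scales: a single condensate forms in time roughly $n^2R$, and it then takes a time of order $n^bR$ to cross the network. Let $\pi_i$ be the law $\pi$ conditioned on $i$ being the unique highest site. The first stage is handled in Section \ref{sec:fast}.

\begin{theorem}[Fast condensation]\label{th:fast}
There is a constant $C_0=C_0(r,\rho)$ with the following property. For any network and any initial law, there is a time
\[
s\le t_0:=C_0n^2R\ln^2n
\]
at which the law of $X(s)$ is within total-variation distance $o(1)$ of a mixture of $\pi_1,\ldots,\pi_n$. The error is uniform in the network and the initial law.
\end{theorem}

Note that $t_0=o(\tau)$ precisely because $b>2$. The proof uses the highest site as a reservoir for all the others. A Hardy inequality shows that this reservoir is large, and this yields a defective log-Sobolev inequality.

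Section \ref{sec:gap} proves Theorem \ref{th:gap}. The lower bound on the gap comes from moving the condensate particle by particle. For the upper bound, the difficulty is that on a general network, the condensate may hop between nearby sites many times during one long jump. We address it in two steps. First, we show that the gap of $\bY$ is nearly attained by a function that is Lipschitz for the resistance metric. Second, we test the increments of $\bX$ over a carefully chosen time interval, instead of its Dirichlet form. A hop from $i$ to $j$ takes a time of about $n^2R_{ij}$, so the triangle inequality bounds the combined effect of all short hops at once.

Section \ref{sec:profile} proves Theorem \ref{th:profile}. Total variation requires following the exact site of the condensate. For this we construct a substitute for the height $x_j$ whose Dirichlet energy is asymptotically minimal.

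\section{Fast formation of the condensate}\label{sec:fast}

\subsection{Preliminaries}

The letters $C,c$ denote positive constants that depend only on $r$ and $\rho$, and on any parameter shown as a subscript. We take $n$ large. All error terms are uniform in $P$. For functions on $[n]$, $\Var$ is the variance under the uniform law, and $\langle u,x\rangle=\sum_ku(k)x_k$.

\paragraph{Electrical networks.} Set $\cD(u,u'):=\frac12\sum_{k,l}P(k,l)(u(k)-u(l))(u'(k)-u'(l))$ and $\cD(u):=\cD(u,u)$. For a non-empty set $S$ and $j\notin S$, let $u_{Sj}(k)$ be the probability that the $P$-walk from $k$ hits $j$ before $S$. We write $u_{ij}$ when $S=\{i\}$. Recall (see, e.g., \cite{LP}) that $R_{ij}$ is a metric, that $\cD(u_{Sj})$ is the escape probability from $j$ to $S$, and that
\begin{equation}\label{network}
\cD(u_{ij},u)=\frac{u(j)-u(i)}{R_{ij}},\qquad|u(j)-u(i)|^2\le R_{ij}\cD(u),\qquad\frac1R\le\cD(u_{Sj})\le1\wedge\sum_{i\in S}\frac1{R_{ij}}.
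\end{equation}
Computing $\cD(u_{ij},u_{ik})$ in two ways gives
\begin{equation}\label{nearby}
u_{ij}(k)\le R_{ik}/R_{ij},\qquad\text{and likewise}\qquad1-u_{ij}(k)\le R_{jk}/R_{ij}.
\end{equation}
If $G_i$ is the zero-mean solution to $(\mathrm{Id}-P)G_i=\delta_i-\frac1n$, then $G_j-G_i$ equals $R_{ij}u_{ij}$ up to an additive constant, and $\cD(G_j-G_i)=R_{ij}$.

\paragraph{Dirichlet form.} Write $\pi(x)=Z^{-1}\prod_i\nu(x_i)$. We extend $\pi$ by the same formula, with the same $Z$, to the set $\hO$ of configurations $\xi$ with $m-1$ particles. For a function $f$ on $\Omega$, set $f_\xi(k):=f(\xi+\delta_k)$. Since $\pi(\xi+\delta_k)r(\xi_k+1)=\pi(\xi)$, we have the identity of \cite{HSgap}:
\begin{equation}\label{dirichlet}
\cE(f,g):=-\pi(f\cL g)=\sum_{\xi\in\hO}\pi(\xi)\cD(f_\xi,g_\xi).
\end{equation}
If $F$ takes values in a normed space, we define $\cD(F_\xi)$ with squared norms of differences, and $\cE(F):=\sum_\xi\pi(\xi)\cD(F_\xi)$. The bound $\|\cD(u,F_\xi)\|^2\le\cD(u)\cD(F_\xi)$ and the first two parts of (\ref{network}) remain valid.

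\paragraph{Hardy's inequality.} For $q>1$, $a_0\le\infty$ and any sequence $f$,
\begin{equation}\label{hardy}
\sum_{a\le a_0}(1+a)^{-q}(f(a)-f(0))^2\le C_q\sum_{a<a_0}(1+a)^{2-q}(f(a+1)-f(a))^2.
\end{equation}
Indeed, with $q'=\frac{q-1}2$, Cauchy--Schwarz bounds $(f(a)-f(0))^2$ by $C_q(1+a)^{q'}\sum_{k<a}(1+k)^{1-q'}(f(k+1)-f(k))^2$, and it remains to exchange the sums.

\paragraph{Typical configurations.} We fix once and for all
\[
\alpha:=\frac{b-2}{6b},\qquad p:=\frac{b\wedge4}2\in(1,b-1),\qquad\ell:=n^{1-3\alpha},\qquad\sigma:=n^{1-2\alpha}.
\]
These satisfy $n\le\ell^p$, $n\ell^{1-b}\le n^{-\alpha}$ and $(n\ell^{1-b})^2=n^{2-b-6\alpha}$. The \emph{piles} of $x\in\Z_+^n$ are the elements of $S(x):=\{k\colon x_k>\ell\}$. Let $K$ be a large constant, and let $\cU$ consist of the constant function $1$ and all the $u_{Sj}$ with $|S|\le K$. We call $x$ \emph{good} if $|S(x)|\le K$ and
\begin{equation}\label{good}
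\Big|\langle u,x-\rho_c\rangle-\sum_{k\in S(x)}u(k)x_k\Big|\le\sigma\qquad\text{for all }u\in\cU,
\end{equation}
and \emph{bad} otherwise. In particular, the piles of a good $x\in\Omega$ hold between $D-\sigma$ and $D+\sigma$ particles in total. Finally, set
\[
\Omega_i:=\{x\in\Omega\colon S(x)=\{i\},\ |x_i-D|\le\sigma\},\qquad\nu_i(x):=\prod_{k\ne i}\nu(x_k).
\]
Each $\nu_i$ is a sub-probability measure on $\Omega$, and also on $\hO$. The next lemma is a quantitative form of the description of $\pi$ in \cite{AL}.

\begin{lemma}[Equilibrium]\label{lm:eq}
If $K$ is large enough, the following hold.
\begin{enumerate}
\item[(a)] $Z=(1+O(n^{-\alpha}))\,nc_\nu D^{-b}$, $\nu_i(\Omega_i)\ge1-Cn^{-\alpha}$, and $\sum_i\nu_i\le Cn\pi$ on $\Omega\cup\hO$.
\item[(b)] In both $\Omega$ and $\hO$, the bad configurations have $\pi$-mass at most $Cn^{-9b}$. For $k\in\{1,2\}$ and $\ell\le\ell'\le m$, those with more than $k$ sites above height $\ell'$ have mass at most $C(n\ell'^{\,1-b})^k$.
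\item[(c)] Let $f\colon\Omega\to[0,1]$ equal $1$ on the good part of $\Omega_i$, and vanish at every good $x$ with $i\notin S(x)$. Then $\|nf\pi-\nu_i\|_1\le Cn^{-\alpha}$. In particular, $\|\pi_i-\nu_i\|_1\le Cn^{-\alpha}$, $\pi_i\le2n\pi$, and $\|\frac1n\sum_i\pi_i-\pi\|_1\le Cn^{-\alpha}$.
\end{enumerate}
\end{lemma}

We will combine (b) with the exchangeability of $\pi$: if $E$ is a permutation-invariant event on which $|S|\le K$, then
\begin{equation}\label{exch}
\pi(E,\ i\in S)\le\frac Cn\pi(E),\qquad\pi(E,\ \{i,j\}\subseteq S)\le\frac C{n^2}\pi(E)\quad(i\ne j).
\end{equation}

\begin{proof}
Let $x$ have law $\nu^{\otimes n}$ and let $0\le u\le1$. Since $\nu$ has a finite $p$-th moment, $\sum_ku(k)x_k\mathbf1_{(x_k\le\ell)}$ has variance at most $Cn\ell^{2-p}\le C\ell^2$, and its mean is within $Cn\ell^{1-p}\le C\ell$ of $\rho_c\sum_ku(k)$. By Bernstein's inequality, it is within $\sigma/2$ of this value except with probability $2e^{-cn^\alpha}$. Moreover, $|S(x)|\ge k$ has probability at most $(Cn\ell^{1-b})^k$. This proves the bound on $\nu_i(\Omega_i)$, and shows that $x$ is bad with probability at most $n^{-10b}$ if $K$ is large.

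A good configuration in $\Omega$ or $\hO$ has a site of height at least $D/(2K)$, and this height is determined by the other coordinates. Those with more than $k$ sites above $\ell'$ thus have $\nu^{\otimes n}$-mass at most $Cn^{1-b}(n\ell'^{\,1-b})^k$. A good $x\in\Omega$ with a single pile lies in some $\Omega_i$, where $\nu^{\otimes n}=(1+O(\sigma/n))c_\nu D^{-b}\nu_i$. The estimate of $Z$ and (b) follow. Next, $\sum_i\nu_i(x)=Z\pi(x)\sum_i1/\nu(x_i)\le CZn^b\pi(x)$, which completes (a).

For (c), we have $n\pi=(1+O(n^{-\alpha}))\nu_i$ on $\Omega_i$. Moreover, by (b) and (\ref{exch}), the good configurations with a pile at $i$ and another elsewhere have $n\pi$-mass at most $Cn^{-\alpha}$. The statements on $\pi_i$ follow by taking for $f$ the indicator that $i$ is the unique highest site.
\end{proof}

\subsection{A Hardy inequality for the highest site}

In the rest of this section, $g\colon\Omega\to\R$ satisfies $\pi(g^2)=1$, and we set $\mu:=g^2\pi$ and $\ee:=R\,\cE(g)$. The geometry will only be used through the following consequence of (\ref{network}) and (\ref{dirichlet}):
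\begin{equation}\label{osc}
\sum_{\xi\in\hO}\pi(\xi)\omega(\xi)^2\le\ee,\qquad\text{where}\quad\omega(\xi):=\max_{k,l}|g_\xi(k)-g_\xi(l)|.
\end{equation}
Write $x_\star:=\max_kx_k$, and let $i_\star=i_\star(x)$ be the smallest index achieving this maximum.

\begin{proposition}[The highest site is large and dominant]\label{pr:max}
We have $\mu(x_\star^{-2})\le C(n^{-2}+\ee)$. Moreover, for every $\kappa>0$,
\begin{equation}\label{dominant}
\mu\bigg(\frac n{x_\star^3}\sum_{k\ne i_\star}(1+x_k)^2\bigg)\le\kappa+C_\kappa\left(n^{-1}+n^2\ee\right).
\end{equation}
\end{proposition}

We first rule out a bounded maximum, by gathering particles locally.

\begin{lemma}[Bounded heights]\label{lm:bounded}
For each fixed integer $a\ge1$, $\mu(x_\star\le a)\le C_a(n^{-3}+\ee)$.
\end{lemma}

\begin{proof}
Fix an integer $k\ge4a/\rho$ and partition $[n]$ into blocks with sizes between $k$ and $2k$. Let $x_\star\le a$, and call a block \emph{heavy} if it holds more than $a$ particles. The other blocks hold at most $an/k\le m/2$ particles, so there are at least $m/(4ka)$ heavy blocks. For a heavy block $B$, let $x^B$ be obtained by moving all particles of $B$ to its first site. Then
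\[
g(x)^2\le\frac{C_a}n\sum_{B\text{ heavy}}\left(g(x^B)^2+(g(x)-g(x^B))^2\right).
\]
The configuration $x^B$ has exactly one site above $a$, which identifies $B$. Hence it arises from at most $C_a$ pairs $(x,B)$. Also, $\pi(x)\le C_a\pi(x^B)$ and $x^B_\star\le2ka$.

We can go from $x$ to $x^B$ in at most $2ka$ moves $\xi+\delta_i\to\xi+\delta_j$ inside $B$. Each such $\xi$ satisfies $\pi(x)\le C_a\pi(\xi)$ and arises from at most $C_an$ pairs $(x,B)$. Summing against $\pi$ and using (\ref{osc}), we get
\[
\mu(x_\star\le a)\le\frac{C_a}n\mu(x_\star\le2ka)+C_a\ee.
\]
Three applications of this bound prove the claim.
\end{proof}

For $k\ne i_\star(x)$, let $x^k$ be obtained from $x$ by moving all particles of $k$ to $i_\star(x)$.

\begin{lemma}[Merging into the highest site]\label{lm:merge}
For $q\in\{1,p\}$,
\[
\sum_{x\in\Omega}\frac{\pi(x)}{x_\star^{q+1}}\sum_{k\ne i_\star}(1+x_k)^q\left(g(x)-g(x^k)\right)^2\le Cn\ee.
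\]
\end{lemma}

\begin{proof}
Fix $k$ and $y\in\Omega$ with $y_k=0$, and put $i=i_\star(y)$, $s=y_\star$. The configurations $x$ with $x^k=y$ form a \emph{fibre} $\{y+a(\delta_k-\delta_i)\colon0\le a\le a_0\}$, where $a_0\le s/2$. On it, $i_\star(x)=i$ and
\begin{equation}\label{fibre}
\frac{\pi(x)}{x_\star^{q+1}}=\frac{\pi(y)\,\nu(a)\nu(s-a)}{\nu(0)\nu(s)(s-a)^{q+1}}\asymp\frac{\pi(y)}{s^{q+1}}(1+a)^{-b}.
\end{equation}
Apply (\ref{hardy}) with exponent $b-q>1$. Writing $\xi^a=y+a\delta_k-(a+1)\delta_i$, the fibre contributes at most
\[
C\sum_{a<a_0}\pi(\xi^a)\frac{(1+a)^{q+2}}{s^{q+1}}\omega(\xi^a)^2\le C\sum_{a<a_0}\pi(\xi^a)(1+\xi^a_k)\,\omega(\xi^a)^2.
\]
The pair $(\xi^a,k)$ determines $y=(\xi^a+\delta_k)^k$ and $a$. Since $\sum_k(1+\xi_k)\le n+m$, we conclude by (\ref{osc}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:max}]
Choose $\rho'<\rho$ and $\epsilon\in(0,1)$ with $(1+\epsilon)\rho_c<(1-\epsilon)\rho'$. On a fibre,
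\[
(a-\rho')g(x)^2\le\left((1+\epsilon)a-(1-\epsilon)\rho'\right)g(y)^2+C(1+a)(g(x)-g(y))^2.
\]
Use the weights (\ref{fibre}) with $q=1$. The weighted mean of $a$ over $[0,a_0]$ is at most its weighted mean over $[0,s/2]$, which tends to $\rho_c$ as $s\to\infty$ by dominated convergence. So the first term on the right has a non-positive weighted sum once $s$ exceeds some constant $a_1$. On the other fibres, $x_\star\le a_1$ and $(x_k-\rho')/x_\star^2\le1$. By Lemmas \ref{lm:bounded} and \ref{lm:merge},
\[
\mu\bigg(\frac1{x_\star^2}\sum_{k\ne i_\star}(x_k-\rho')\bigg)\le Cn\ee+n\mu(x_\star\le a_1)\le C(n^{-2}+n\ee).
\]
The integrand on the left is at least $2cnx_\star^{-2}-x_\star^{-1}\ge cnx_\star^{-2}-C/n$. This proves the first claim.

For the second, we use $(1+x_k)^2/x_\star^2\le C(1+x_k)^p/x_\star^p$ and $g(x)^2\le2g(x^k)^2+2(g(x)-g(x^k))^2$. Since $\sum_a(1+a)^{p-b}<\infty$, (\ref{fibre}) and Lemma \ref{lm:merge} bound the left-hand side of (\ref{dominant}) by $Cn^2\mu(x_\star^{-p-1})+Cn^2\ee$. Finally, $\mu(x_\star^{-p-1})\le a^{1-p}\mu(x_\star^{-2})+\mu(x_\star\le a)$, and we take $a$ large.
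\end{proof}

\subsection{Comparison with independent sites}

Comparing the sites outside the condensate with independent birth-and-death chains is an idea from \cite{AGL}. To apply it on the whole of $\Omega$, we select the reservoir in a smooth way. Set
\[
\Sigma(x):=\sum_k\frac{x_k^2}{\nu(x_k)},\qquad\psi_i(x):=\frac{x_i}{\sqrt{\Sigma(x)}},\qquad\chi_i:=\sqrt{\frac nZ}\,\psi_i,\qquad\phi_i:=g\chi_i.
\]
Since $\sum_i\psi_i(x)^2/\nu(x_i)=1$, we have
\begin{equation}\label{mixture}
\pi=\frac1n\sum_i\chi_i^2\nu_i,\qquad\mu=\frac1n\sum_i\phi_i^2\nu_i.
\end{equation}
We view $\phi_i$ and $\chi_i$ as functions of $y=(x_k)_{k\ne i}\in\Z_+^{n-1}$, equal to $0$ when $\sum_ky_k\ge m$. The symbols $\EE_i,\Var_i,\Ent_i$ refer to the law $\nu^{\otimes(n-1)}$ of $y$. As usual, $\Ent(f)=\EE[f\ln f]-\EE[f]\ln\EE[f]$.

\begin{proposition}[Functional inequalities]\label{pr:lsi}
For every $\kappa>0$,
\[
\frac1n\sum_i\Var_i(\phi_i)\le\kappa+C_\kappa(n^{-1}+n^2\ee),\qquad\Ent_\pi(g^2)\le C(1+n^2\ee)\ln n.
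\]
\end{proposition}

\begin{proof}
Consider the quantity
\begin{align*}
\cI&:=\frac1n\sum_i\sum_{k\ne i}\EE_i\left[(1+y_k)^2(\phi_i(y+\delta_k)-\phi_i(y))^2\right]\\
&=\sum_{\xi\in\hO}\pi(\xi)\sum_{i\ne k}\frac{(1+\xi_k)^2}{\nu(\xi_i)}\left((g\psi_i)(\xi+\delta_k)-(g\psi_i)(\xi+\delta_i)\right)^2.
\end{align*}
With $x=\xi+\delta_i$ and $x'=\xi+\delta_k$, the last square is at most
\[
2\psi_i(x')^2\omega(\xi)^2+2g(x)^2(\psi_i(x')-\psi_i(x))^2.
\]
Since $\sum_{i\ne k}\psi_i(x')^2/\nu(\xi_i)\le1$ for each $k$, the first term contributes at most $2(n+m)^2\ee$.

For the second, note that $\Sigma(x)\wedge\Sigma(x')\ge cx_\star^{b+2}$, and that $|\Sigma(x)-\Sigma(x')|\le Cx_\star^{b+1}$ by (\ref{rates}). Hence $(\psi_i(x')-\psi_i(x))^2\le Cx_\star^{-b-2}$. Moreover, $\pi(\xi)\le C\pi(x)$ and $1/\nu(\xi_i)\le C(1+x_i)^2x_\star^{b-2}$. The second term thus contributes at most
\[
C\mu\bigg(\frac1{x_\star^4}\sum_{i\ne k}(1+x_i)^2(1+x_k)^2\bigg)\le C\mu\bigg(\frac n{x_\star^3}\sum_{k\ne i_\star}(1+x_k)^2\bigg),
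\]
because one of $i,k$ differs from $i_\star$. By (\ref{dominant}), $\cI\le\kappa+C_\kappa(n^{-1}+n^2\ee)$ for every $\kappa>0$.

By (\ref{hardy}), $\Var_\nu(f)\le C\sum_a\nu(a)(1+a)^2(f(a+1)-f(a))^2$. Tensorization of the variance gives $\frac1n\sum_i\Var_i(\phi_i)\le C\cI$, which is the first claim.

On a finite probability space with smallest atom $p_0\le1/3$, we have $\Ent(f^2)\le3\ln(1/p_0)\Var(f)$ \cite[Theorem A.1]{DSC}. Merging $[m,\infty)$ into one atom, we get $\Ent_\nu(f^2)\le C\ln n\,\Var_\nu(f)$ whenever $f$ vanishes on $[m,\infty)$. Tensorization of the entropy then gives $\frac1n\sum_i\Ent_i(\phi_i^2)\le C\cI\ln n$. Finally, $\chi_i^2\ge n^{-C}$ wherever $\chi_i\ne0$, and $\EE_i[\phi_i^2]\le n$. By (\ref{mixture}),
\[
\Ent_\pi(g^2)=\frac1n\sum_i\EE_i\left[\phi_i^2\ln\frac{\phi_i^2}{\chi_i^2}\right]\le\frac1n\sum_i\Ent_i(\phi_i^2)+C\ln n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fast}]
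Write the law of $X(t)$ as $g_t^2\pi$ with $g_t\ge0$. Recall that $\frac{\mathrm d}{\mathrm dt}\Ent_\pi(g_t^2)\le-4\cE(g_t)$ \cite[Lemma 2.7]{DSC}. The initial entropy is at most $Cn$, because $\pi(x)\ge\prod_ic(1+x_i)^{-b}\ge e^{-Cn}$. By Proposition \ref{pr:lsi} and Gr\"onwall's lemma, the entropy at time $t_0/2$ is at most $C\ln n$ if $C_0$ is large. Hence some $s\in[t_0/2,t_0]$ satisfies $n^2R\,\cE(g_s)\le C/\ln n$.

For $g=g_s$, we then have $\frac1n\sum_i\Var_i(\phi_i)=o(1)$. By (\ref{mixture}) and Cauchy--Schwarz, $\mu$ is within $o(1)$ of $\frac1n\sum_i\EE_i[\phi_i]^2\nu_i$, and these weights sum to $1-o(1)$. Lemma \ref{lm:eq}(c) allows us to replace $\nu_i$ with $\pi_i$.
\end{proof}

We will also need to know that slow observables are determined by the position of the condensate.

\begin{corollary}[Slow observables]\label{co:slow}
If $\pi(g)=0$, $\pi(g^2)=1$ and $n^2\ee\to0$, then the function $\bar g\colon i\mapsto\nu_i(g)$ satisfies $\Var(\bar g)\to1$.
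\end{corollary}

\begin{proof}
Proposition \ref{pr:lsi} for the constant function gives $\Var_i(\chi_i)\to0$, by symmetry. As $\chi_i\ge0$ and $\EE_i[\chi_i^2]=1$, we get $\EE_i[(\chi_i-1)^2]\to0$. Now let $a_i=\EE_i[\phi_i]$. Proposition \ref{pr:lsi} gives $\frac1n\sum_ia_i^2\to1$, while $0=\pi(g)=\frac1n\sum_i\EE_i[\phi_i\chi_i]=\frac1n\sum_ia_i+o(1)$. Finally, $(a_i-\bar g_i)^2\le\EE_i[(\chi_i-1)^2]\,\nu_i(g^2)$, and $\sum_i\nu_i(g^2)\le Cn$.
\end{proof}

\section{The relaxation time}\label{sec:gap}

\subsection{Regularity for the capacity walk}

Consider the metric $d(i,j):=R_{ij}/R$, which has diameter $1$. For $s\ge0$, set
\[
\cQ_s(\varphi):=\frac1{2n^2}\sum_{i\ne j}\frac{(\varphi_i-\varphi_j)^2}{d(i,j)+s},\qquad\gamma_s:=\min_{\varphi\text{ non-constant}}\frac{\cQ_s(\varphi)}{\Var(\varphi)},
\]
and write $\cQ=\cQ_0$, $\gamma=\gamma_0$. The Dirichlet form of $\bY$ is $\cQ/\tau$, so $\trel(\bY)=\tau/\gamma$. We fix
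\[
s_0:=n^{-\alpha/20},\qquad s_1:=s_0^2,\qquad L:=n^{\alpha/4}.
\]

\begin{proposition}[Lipschitz near-minimizer]\label{pr:lip}
We have $1\le\gamma\le C$ for a universal constant $C$. Moreover, there is a non-constant $\varphi\colon[n]\to[-L,L]$ which is $L$-Lipschitz for $d$ and satisfies
\[
\cQ(\varphi)\le(\gamma_{s_1}+o(1))\Var(\varphi),\qquad\Var(\varphi)\ge\frac{|U|}n,
\]
where $U$ is the set of sites within distance $s_0$ of the support of $\varphi$. In particular, $\gamma_{s_1}=\gamma-o(1)$.
\end{proposition}

\begin{proof}
Given a site $o$, let $V(s)$ be the proportion of sites within distance $s$ of $o$. The \emph{bump} of radius $s$ at $o$ is $\varphi_i=1\wedge(2-d(o,i)/s)_+$. It satisfies $(\varphi_i-\varphi_j)^2/d(i,j)\le1/(s\vee d(i,j))$. Its mean square is at least $V(s)$, and its variance is at least its mean square times the proportion of sites at which it vanishes.

\emph{Bounds on $\gamma$.} Since $d\le1$, we have $\gamma\ge1$. One endpoint $o$ of a diameter has at most $n/2$ sites in its open ball of radius $1/2$. Let $s$ be the largest number in $\{\frac14,\frac18,\ldots\}$ with $V(s)\ge s^2$. Then $V(s')\le4s'^2$ for all $s'\in\{2s,4s,\ldots\}$. The bump of radius $s$ has variance at least $s^2/2$, and
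\[
\cQ(\varphi)\le V(2s)\bigg(\frac{V(4s)}s+\sum_{s'\in\{4s,8s,\ldots,1\}}\frac{2V(2s')}{s'}\bigg)\le Cs^2.
\]

For the second claim, we fix $\kappa\in(0,1)$ and allow an extra error $C\kappa\Var(\varphi)$; a diagonal argument then removes it. Set $w_s(i,j):=1/(d(i,j)+s)$ and $q_s(i):=\frac1n\sum_jw_s(i,j)$, the term $j=i$ being included.

\emph{First case: $q_{s_0}(i)\ge\gamma_{s_1}+\kappa$ for all $i$.} Since $s\mapsto\gamma_s$ is bounded and non-increasing, some $s\in[s_1,s_0]$ has $\gamma_s-\gamma_{2s}=o(1)$. Write $w=w_s$ and $q=q_s$. Then $q-\gamma_s\ge\kappa$, and hence $q-\gamma_s\ge c_\kappa q$. Let $\varphi$ minimize $\cQ_s$ among functions with mean $0$ and variance $1$, and set
\[
E_i:=\frac sn\sum_jw(i,j)^2(\varphi_i-\varphi_j)^2.
\]
From $w_s-w_{2s}\ge sw^2/2$ we get $\frac1n\sum_iE_i\le4(\gamma_s-\gamma_{2s})=o(1)$. The eigenvalue equation reads $(q(i)-\gamma_s)\varphi_i=\frac1n\sum_jw(i,j)\varphi_j$. It implies $|\varphi_i|\le1/(\kappa s)$ and
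\[
(q(k)-\gamma_s)(\varphi_k-\varphi_i)=\frac1n\sum_j\left(w(k,j)-w(i,j)\right)(\varphi_j-\varphi_i).
\]
If $d(i,k)\le s$, then $|w(k,j)-w(i,j)|\le2d(i,k)w(i,j)^2$ and $q(k)\ge q(i)/2$. Since $w\le1/s$, Cauchy--Schwarz yields
\begin{equation}\label{smooth}
(\varphi_k-\varphi_i)^2\le C_\kappa\frac{d(i,k)^2}{s^2}\,\frac{E_i}{q(i)}\qquad\text{whenever }d(i,k)\le s.
\end{equation}
As $E_i\le4\|\varphi\|_\infty^2q(i)$, the function $\varphi$ is $C_\kappa s^{-2}$-Lipschitz, and $C_\kappa s^{-2}\le L$. At most $2snq(i)$ sites lie within distance $s$ of $i$. By (\ref{smooth}), the pairs at distance at most $s$ thus contribute at most $\frac{C_\kappa}n\sum_iE_i$ to $\cQ(\varphi)$. For the other pairs, $1/d\le w+2sw^2$. Hence $\cQ(\varphi)\le\gamma_s+o(1)\le\gamma_{s_1}+o(1)$, and $\Var(\varphi)=1\ge|U|/n$.

\emph{Second case: $q_{s_0}(o)<\gamma_{s_1}+\kappa$ for some $o$.} Let $a=4/\kappa$. Summing over the scales $s\in\{s_0,2s_0,4s_0,\ldots\}$ below $\sqrt{s_0}$, we have
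\[
\sum_s\frac{V(as)}s\le4a\,q_{s_0}(o)\le C_\kappa,\qquad\sum_s\ln\frac{V(4s)}{V(s)}\le2\ln n.
\]
There are at least $c\ln n$ such scales, so one of them has $V(as)/s=o(1)$ and $V(4s)\le CV(s)$. Let $\varphi$ be the bump of this radius. Its mean square is $(1+o(1))\Var(\varphi)$. The pairs with both sites within distance $as$ of $o$ contribute at most $V(2s)V(as)/s=o(\Var(\varphi))$ to $\cQ(\varphi)$. If $\varphi_i\ne0$ and $d(o,j)>as$, then $1/d(i,j)\le\frac{a+1}{a-2}w_{s_0}(o,j)$. Therefore
\[
\cQ(\varphi)\le\left(\tfrac{a+1}{a-2}\,q_{s_0}(o)+o(1)\right)\Var(\varphi)\le(\gamma_{s_1}+C\kappa)\Var(\varphi).
\]
Finally, $|U|/n\le V(4s)\le C\Var(\varphi)$, so a constant multiple of $\varphi$ has all the required properties.
\end{proof}

\subsection{Lower bound on the spectral gap}

Fix $i\ne j$. Below, $\zeta$ ranges over configurations on $[n]\setminus\{i,j\}$ with $s=s(\zeta):=m-\sum_k\zeta_k\ge0$, and $\nu(\zeta):=\prod_k\nu(\zeta_k)$. For a function $F$ on $\Omega$ with values in a normed space, set
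\[
\bar F_j:=\nu_j(F),\qquad F_j^i:=\sum_\zeta\nu(\zeta)F(\zeta+s\delta_j).
\]
For $\xi\in\hO$, define
\[
A_{ij}(\xi):=\frac{\theta Z}{n\,\nu(\xi_i)\nu(\xi_j)}\asymp\frac{(1+\xi_i)^b(1+\xi_j)^b}{n^{2b+1}},\qquad A(\xi):=\sum_{i<j}A_{ij}(\xi)\le\frac Cn.
\]
If $\zeta$ is the restriction of $\xi$, then $\pi(\xi)A_{ij}(\xi)=\frac\theta n\nu(\zeta)$. Moving $s$ particles from $i$ to $j$ one at a time thus gives the exact identity
\begin{equation}\label{telescope}
\sum_{\xi\in\hO}\pi(\xi)A_{ij}(\xi)\left(F_\xi(j)-F_\xi(i)\right)=\frac\theta n\left(F_j^i-F_i^j\right).
\end{equation}

\begin{lemma}[Cost of the transfer]\label{lm:cost}
For all $i\ne j$, $\ \sum_\xi\pi(\xi)A_{ij}(\xi)A(\xi)\le(1+Cn^{-\alpha})\,\theta/n$.
\end{lemma}

\begin{proof}
The sum equals $\frac\theta n\sum_\zeta\nu(\zeta)\sum_\xi A(\xi)$, where $\xi$ ranges over the extensions of $\zeta$ in $\hO$. The inner sum is always at most $C$. As in Lemma \ref{lm:eq}, outside a set of $\nu$-mass $Cn^{-\alpha}$, we have $\max_k\zeta_k\le\ell$ and $|s-D|\le\sigma$. For such $\zeta$,
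\[
A-A_{ij}\le Cn^{-b-1}\sum_k(1+\zeta_k)^b\le\frac Cn\left(\frac\ell n\right)^{b-1}\le Cn^{-1-\alpha}.
\]
Moreover, $1/\nu(a)=a^b/c_\nu+O((1+a)^{b-1})$. By a Riemann sum, Lemma \ref{lm:eq}(a) and (\ref{theta}),
\[
\sum_\xi A_{ij}(\xi)=(1+O(n^{-1}))\,\frac{\theta Z}n\,\frac{I_bs^{2b+1}}{c_\nu^2}=1+O(n^{-\alpha}).\qedhere
\]
\end{proof}

\begin{lemma}[Endpoints]\label{lm:end}
$\displaystyle\frac1n\sum_j\max_{i\ne j}\|F_j^i-\bar F_j\|^2\le Cn^{-\alpha}\pi(\|F\|^2)+CnR\,\cE(F)$.
\end{lemma}

\begin{proof}
Set $a_0=\lceil n^{1/(2b)}\rceil$ and write
\[
\bar F_j-F_j^i=\sum_\zeta\sum_{a\ge0}\nu(\zeta)\nu(a)\left[\mathbf1_{(a\le s)}F(\zeta+a\delta_i+(s-a)\delta_j)-F(\zeta+s\delta_j)\right].
\]
When $a\le a_0\wedge s$, the norm of the bracket is at most the sum of $\sqrt{R\cD(F_\xi)}$ over the extensions $\xi$ of $\zeta$ with $\xi_i<a_0$. For these, $\nu(\zeta)\le C\sqrt n\,\nu_j(\xi)$. The other pairs $(\zeta,a)$ have total weight at most $Ca_0^{1-b}+1-\nu_j(\Omega)\le Cn^{-\alpha}$. Using Cauchy--Schwarz on each part, together with $\nu(\zeta)=\nu_j(\zeta+s\delta_j)/\nu(0)$, we get
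\[
\|F_j^i-\bar F_j\|^2\le CnR\sum_\xi\nu_j(\xi)\cD(F_\xi)+Cn^{-\alpha}\nu_j(\|F\|^2).
\]
It remains to use $\sum_j\nu_j\le Cn\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gap}, first half]
Let $\lambda=1/\trel(\bX)$. We show that $\tau\lambda\ge\gamma-o(1)$, and we may assume that $\tau\lambda\le\gamma$. Let $F$ be an eigenfunction with $\pi(F)=0$, $\pi(F^2)=1$ and $\cE(F)=\lambda$. Then $n^2R\,\cE(F)\le Cn^{2-b}$, so $\Var(\bar F)\to1$ by Corollary \ref{co:slow}. By (\ref{telescope}), (\ref{network}), Cauchy--Schwarz and Lemma \ref{lm:cost},
\[
\frac\theta n\,\frac{(F_j^i-F_i^j)^2}{R_{ij}}\le(1+o(1))\sum_\xi\pi(\xi)\frac{A_{ij}(\xi)}{A(\xi)}\cD(F_\xi).
\]
Summing over $i<j$ gives $\frac1{n^2}\sum_{i<j}(F_j^i-F_i^j)^2/d(i,j)\le(1+o(1))\tau\lambda$. Lemma \ref{lm:end} now yields
\[
\sqrt{\gamma_{s_1}\Var(\bar F)}\le\sqrt{\cQ_{s_1}(\bar F)}\le\sqrt{(1+o(1))\tau\lambda}+C\sqrt{n^{-\alpha}/s_1}.
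\]
The last term tends to $0$, and $\gamma_{s_1}=\gamma-o(1)$ by Proposition \ref{pr:lip}.
\end{proof}

\subsection{Upper bound on the spectral gap}

Set $\eta:=(\ln n)^{-3}$. As in \cite{BL}, we interpolate between two positions of the condensate using
\[
H(z):=\frac1{I_b(1-4\eta)^{2b+1}}\int_{-\infty}^z(y-2\eta)_+^b(1-2\eta-y)_+^b\dd y.
\]
This function equals $0$ for $z\le2\eta$ and satisfies $H(1-z)=1-H(z)$ and $|H'|+|H''|\le C$. By Lemma \ref{lm:eq}(a) and the asymptotics of $\nu$, for $\xi\in\hO$,
\begin{equation}\label{slope}
\xi_j\ge(z-\eta)D\ \text{ and }\ \xi_i\ge(1-z-\eta)D\quad\Longrightarrow\quad\frac{H'(z)}D\le(1+C\eta)A_{ij}(\xi).
\end{equation}

\paragraph{The test function.} Take $\varphi$ and $U$ from Proposition \ref{pr:lip}. Call $x\in\Omega$ \emph{regular} if it is good and has at most two piles. We define a number $h(x)$ and a vector $v(x)\in\R^n$, which will play the role of the gradient of $h$. If $x$ is regular with piles $i\ne j$, we set $z=x_j/(x_i+x_j)$ and
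\[
h(x):=\varphi_i+(\varphi_j-\varphi_i)H(z),\qquad v(x):=\frac{H'(z)}D\,\frac{\varphi_j-\varphi_i}{R_{ij}}\,(G_j-G_i).
\]
Both expressions are symmetric in $i,j$. If $x$ is regular with a single pile $i$, we set $(h,v)=(\varphi_i,0)$. If $x$ is not regular, we set $(h,v)=(0,0)$. Note that $|h|\le L$.

The \emph{well} $W_i$ consists of the regular $x$ with $x_i\ge(1-\eta)D$. On it, $h=\varphi_i$ and $v=0$. A regular configuration outside the wells is called \emph{split}; it has two piles, both of height at least $\eta D/2$. By (\ref{good}),
\begin{equation}\label{wells}
\langle u_{ij},y-x\rangle\ge D/2\qquad\text{for }x\in W_i,\ y\in W_j,\ i\ne j.
\end{equation}
In the rest of this section, $\bX$ is stationary, and
\[
t:=n^{-\alpha}D^2R,\qquad\beta:=n^{-\alpha}\ln^{11}n.
\]
Thus $t/\tau\asymp n^{2-b-\alpha}$ and $\sqrt t\,\ln^2n\le D\sqrt{R\beta}$.

\begin{proposition}[Increments]\label{pr:incr}
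$\displaystyle\EE\left[(h(X(t))-h(X(0)))^2\right]\le(2+o(1))\,\frac{\gamma t}\tau\Var(\varphi)$.
\end{proposition}

Before proving this, we explain how it completes the argument.

\begin{proof}[Proof of Theorem \ref{th:gap}, second half, and of Corollary \ref{co:mix}]
By the spectral theorem, the left-hand side above is at least $2(1-e^{-\lambda t})\Var_\pi(h)$. Lemma \ref{lm:eq}(c) gives $n\pi(W_i)\to1$ uniformly in $i$, so $\Var_\pi(h)\ge(1-o(1))\Var(\varphi)$. Since $t/\tau\to0$, we obtain $\tau\lambda\le\gamma+o(1)$. This proves Theorem \ref{th:gap}.

The lower bound on $\tmix$ in Corollary \ref{co:mix} holds for all reversible chains. For the upper bound, a mixture of the $\pi_i$ has density at most $2n$. After a time $s$, its distance to $\pi$ is therefore at most $\sqrt{2n}\,e^{-\lambda s}$. We conclude by Theorem \ref{th:fast}, as $t_0=o(\tau)$.
\end{proof}

\paragraph{Slow linear statistics.} We use the forward-backward decomposition of Lyons and Zheng \cite{LZ}. Let $M(s)$ be the $\R^n$-valued martingale obtained by subtracting from $X(s)-X(0)$ the integral of its drift. Let $M^*$ be the same functional of the process reversed on $[0,t]$, which has the same law. The drifts cancel, so that outside jump times,
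\begin{equation}\label{LZ}
2(X(s)-X(0))=M(s)-M^*(t)+M^*(t-s).
\end{equation}
The predictable variation of $\langle u,M\rangle$ grows at rate $\Gamma(u,X(s))$, where
\[
\Gamma(u,x):=\sum_{k,l}r(x_k)P(k,l)(u(k)-u(l))^2\le C\cD(u).
\]
A martingale started at $0$, with jumps bounded by $a$ and predictable variation bounded by $V$, reaches the level $y$ with probability at most $\exp(-y^2/(2ay+2V))$ \cite{vdG}. Hence, if $(\max u-\min u)^2\le t\cD(u)$, then
\begin{equation}\label{tail}
\sup_{s\le t}\ |\langle u,M(s)\rangle|\vee|\langle u,M^*(s)\rangle|\le\sqrt{t\cD(u)}\,\ln^2n
\end{equation}
except with probability $4e^{-c\ln^2n}$. This statement holds for any time horizon in place of $t$. For our choice of $t$, the condition on $u$ is automatic by (\ref{network}).

Let $\cG$ be the event that (\ref{tail}) holds for all $u\in\cU$ and all $u$ of the form $v(x)-v(y)$. There are at most $n^C$ such vectors, so $\PP(\cG^c)$ decays faster than any power of $n$. By (\ref{LZ}), on $\cG$, any two configurations $x,y$ visited during $[0,t]$ are \emph{close}, in the sense that
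\[
|\langle u,y-x\rangle|\le2\sqrt{t\cD(u)}\,\ln^2n\qquad\text{for all }u\in\cU.
\]

\begin{lemma}[Close configurations]\label{lm:close}
Let $x,y\in\Omega$ be good and close.
\begin{enumerate}
\item[(a)] If $x_i\ge\eta D/2$, then $y$ has a pile within distance $\beta$ of $i$.
\item[(b)] If $x\in W_i$ and $y\in W_j$, then $d(i,j)\le\beta$.
\item[(c)] If $x$ is split and $y$ is regular, then
\[
|h(y)-h(x)-\langle v(x),y-x\rangle|+\sqrt{t\cD(v(y)-v(x))}\,\ln^2n\le CL\beta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $S=S(y)$, assume $i\notin S$, and take $u=u_{Si}$. By (\ref{good}), $\langle u,x-y\rangle\ge\eta D/2-2\sigma$. By (\ref{network}), $t\cD(u)\le Kn^{-\alpha}D^2/d(i,S)$. Hence $d(i,S)\le Cn^{-\alpha}\eta^{-2}\ln^4n\le\beta$. Part (b) follows from (\ref{wells}) in the same way.

For (c), let $i,j$ be the piles of $x$ and $d=d(i,j)$. We have
\begin{equation}\label{vsize}
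\sqrt{t\cD(v(x))}\,\ln^2n\le D\sqrt{R\beta}\cdot\frac{CL}D\sqrt{\frac dR}=CL\sqrt{\beta d}.
\end{equation}
Suppose first that $d\le4\beta$. Up to a constant, $v(x)$ is a multiple of $u_{ij}$, so $|\langle v(x),y-x\rangle|\le CL\beta$. By (a), every site with $y_k\ge\eta D/2$ is within distance $5\beta$ of $i$. Hence $h(x)$ and $h(y)$ both equal $\varphi_i+O(L\beta)$, and (\ref{vsize}) shows that the second term is $O(L\beta)$ too.

Suppose now that $d>4\beta$. By (a), $y$ has two distinct piles $i',j'$ with $d(i,i')\vee d(j,j')\le\beta$. Let $z=x_j/(x_i+x_j)$ and $z'=y_{j'}/(y_{i'}+y_{j'})$. By (\ref{good}), (\ref{nearby}) and $\sigma\le\beta n$,
\[
\frac{\langle u_{ij},y-x\rangle}D=z'-z+O(\beta/d).
\]
By closeness, the left-hand side is $O(\sqrt{\beta/d})$, and hence so is $z'-z$. Now
\[
h(y)-h(x)=(\varphi_j-\varphi_i)(H(z')-H(z))+O(L\beta),\qquad|\varphi_j-\varphi_i|\le Ld,
\]
so Taylor's formula bounds the first term in (c).

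For the second term, we compare the three factors defining $v(x)$ and $v(y)$. The values of $H'$ differ by $O(\sqrt{\beta/d})$. The slopes $(\varphi_j-\varphi_i)/R_{ij}$ and $(\varphi_{j'}-\varphi_{i'})/R_{i'j'}$ are at most $L/R$ in absolute value, and differ by at most $4L\beta/(Rd)$. In the seminorm $\sqrt{\cD}$, the vector $G_j-G_i$ has length $\sqrt{Rd}$ and is within $2\sqrt{R\beta}$ of $G_{j'}-G_{i'}$. Altogether, $\sqrt{\cD(v(y)-v(x))}\le\frac{CL}D\sqrt{\beta/R}$, as required.
\end{proof}

Since $\varphi$ may have a very small support, all errors must be localized near $U$. Call $x$ \emph{active} if $(h(x),v(x))\ne(0,0)$. Such an $x$ is regular and has a site of height at least $\eta D/2$ in the support of $\varphi$. By Lemma \ref{lm:close}(a), on $\cG$,
\begin{equation}\label{local}
\begin{array}{c}
\text{if an active configuration is visited during }[0,t],\\
\text{then every good configuration visited during $[0,t]$ has a pile in }U.
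\end{array}
\end{equation}
Let $B_1$ be the set of split configurations with a pile in $U$. Let $B_2$ be the set of non-regular configurations that are bad or have a pile in $U$. By Lemma \ref{lm:eq}(b) and (\ref{exch}),
\[
\pi(B_1)\le C\eta^{1-b}n^{2-b}\frac{|U|}n,\qquad\pi(B_2)\le Cn^{2-b-6\alpha}\frac{|U|}n.
\]
Call a quantity \emph{negligible} if it is $o(\Var(\varphi)\,t/\tau)$. Since $\Var(\varphi)\ge|U|/n\ge1/n$ and $L^2=n^{\alpha/2}$,
\begin{equation}\label{negligible}
L^2\beta^2\pi(B_1),\quad L^2\pi(B_2)\quad\text{and}\quad L^2\PP(\cG^c)\quad\text{are negligible.}
\end{equation}
We can now control the short hops of the condensate, however numerous they are.

\begin{lemma}[Short hops]\label{lm:hops}
Let $\Delta:=h(X(t))-h(X(0))$, and let $\cG'\subseteq\cG$ be the event that $\cG$ holds and $X(0),X(t)$ both lie in wells. Then $\EE[\Delta^2\mathbf1_{\cG'}]$ is negligible.
\end{lemma}

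\begin{proof}
A \emph{passage} from $k$ to $l\ne k$ is a time interval that starts on leaving $W_k$, ends on entering $W_l$, and is spent outside the wells. Call it \emph{fast} if it lasts less than
\[
t_{kl}:=\frac{t\,d(k,l)}\beta=\frac{D^2R_{kl}}{\ln^{11}n}.
\]
Let $F_{kl}$ be the event that such a fast passage occurs in $[0,t]$. By (\ref{wells}), it forces $\langle u_{kl},X\rangle$ to vary by $D/2$ within one of at most $1+t/t_{kl}$ fixed intervals of length $3t_{kl}$. We have $1\le3t_{kl}\cD(u_{kl})=3D^2/\ln^{11}n$. Applying (\ref{LZ}) and (\ref{tail}) on each interval, we obtain
\[
d(k,l)\,\PP(F_{kl})\le4\left(d(k,l)+\beta\right)e^{-c\ln^2n}\le8e^{-c\ln^2n}.
\]
Suppose now that $\cG'$ holds, with $X(0)\in W_i$, $X(t)\in W_j$ and $\Delta\ne0$. By (\ref{local}), all the time outside the wells is spent in $B_1\cup B_2$. Erasing loops from the sequence of visited wells gives a chain of passages from $i$ to $j$ in which no pair $(k,l)$ is repeated. By the triangle inequality,
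\[
d(i,j)\le\frac\beta t\int_0^t\mathbf1_{B_1\cup B_2}(X(s))\dd s+\sum_{k\ne l}d(k,l)\mathbf1_{F_{kl}}.
\]
Moreover, $\Delta^2\le L^2d(i,j)^2\le L^2\beta\,d(i,j)$ by Lemma \ref{lm:close}(b). Take expectations and use (\ref{negligible}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:incr}]
Set
\[
\Xi:=\tfrac12\langle v(X(0)),M(t)\rangle-\tfrac12\langle v(X(t)),M^*(t)\rangle.
\]
We claim that $\EE[(|\Delta|-|\Xi|)_+^2]$ is negligible. As $|\Delta|\le2L$, we may restrict to $\cG\cap\{\Delta\ne0\}$, where (\ref{local}) applies. If $X(0)$ or $X(t)$ is not regular, then it lies in $B_2$, and (\ref{negligible}) applies. If both lie in wells, we use Lemma \ref{lm:hops}. Otherwise both are regular and one lies in $B_1$. In that case, $X(t)-X(0)=\frac12(M(t)-M^*(t))$, Lemma \ref{lm:close}(c) and the definition of $\cG$ give $|\Delta-\Xi|\le CL\beta$, and (\ref{negligible}) applies again. This proves the claim.

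By reversibility,
\[
\EE[\Xi^2]\le\EE\left[\langle v(X(0)),M(t)\rangle^2\right]=\int_0^t\EE\left[\Gamma(v(X(0)),X(s))\right]\dd s.
\]
We have $t\cD(v)\le CL^2$ everywhere by (\ref{vsize}), and $v=0$ on the wells. The same case analysis thus shows that $t\,\EE[\cD(v(X(s))-v(X(0)))]$ is negligible, uniformly in $s\le t$. By Minkowski's inequality,
\[
\sqrt{\EE[\Delta^2]}\le\Big(t\sum_x\pi(x)\Gamma(v(x),x)\Big)^{1/2}+o\left(\sqrt{\Var(\varphi)\,t/\tau}\right).
\]
In the term $(k,l)$ of $\Gamma$, substitute $x=\xi+\delta_k$, so that $\pi(x)r(x_k)=\pi(\xi)$. By (\ref{slope}) and Lemma \ref{lm:cost},
\[
\sum_x\pi(x)\Gamma(v(x),x)\le(2+C\eta)\sum_{i<j}\frac{(\varphi_i-\varphi_j)^2}{R_{ij}}\sum_\xi\pi(\xi)A_{ij}(\xi)^2\le(2+C\eta)\frac{\cQ(\varphi)}\tau.
\]
We conclude using $\cQ(\varphi)\le(\gamma+o(1))\Var(\varphi)$.
\end{proof}

\section{The total-variation profile}\label{sec:profile}

From now on, $P$ is the simple random walk on a connected vertex-transitive graph. The total jump rate of $\bY$, namely $\Lambda:=\theta\sum_{i\ne j}1/R_{ij}$, does not depend on $j$.

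\subsection{Resistances on transitive graphs}

\begin{lemma}[Total jump rate]\label{lm:trans}
We have $R\le7n$ and $c\theta\le\Lambda\le C(\ln n)/\tau$.
\end{lemma}

\begin{proof}
Let $k$ be the degree and $p_t=e^{t(P-\mathrm{Id})}$. Then $R_{ij}=2\int_0^\infty(p_t(i,i)-p_t(i,j))\dd t$. The integrand is non-negative by transitivity, and its average over the neighbours $j$ of $i$ is $-\partial_tp_t(i,i)$. Moreover, $p_t(i,i)\le e^{-t}+1/k$. For neighbours $i,j$, we deduce that
\[
R_{ij}\le2\int_0^{\ln k}p_t(i,i)\dd t+2k\,p_{\ln k}(i,i)\le7.
\]
Hence $R\le7n$ and $\Lambda\ge c\theta$. Now let $s\ge1$, and follow a path from $i$ to a site at resistance $R$ from $i$. For each integer $0\le a\le R/(10s)$, we meet a site $j$ with $R_{ij}\in[10sa,10sa+7]$. The resistance balls of radius $s$ around these sites are disjoint and have equal sizes. So every such ball has at most $10sn/R$ elements. Since $R_{ij}\ge1$ for $i\ne j$, a dyadic sum gives $\sum_{i\ne j}1/R_{ij}\le C(n/R)\ln n$.
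\end{proof}

\subsection{A slow proxy for the height of a site}

Let $S$ range over the non-empty subsets of $[n]\setminus\{j\}$ with $|S|\le K$, and write $c_S:=\cD(u_{Sj})\in[\frac1{7n},1]$. The statistic $\langle u_{Sj},x-\rho_c\rangle$ approximates $x_j$ when $S$ contains the other piles, and is essentially never smaller. We therefore take a soft minimum over $S$, with a penalty on the energy $c_S$:
\[
N_j(x):=-\sigma\ln\sum_Sc_S^{-n^\alpha}\exp\left(-\frac{\langle u_{Sj},x-\rho_c\rangle}\sigma\right),\qquad h_j(x):=H\left(\frac{N_j(x)}D\right).
\]

\begin{lemma}[Energy of the proxy]\label{lm:proxy}
The function $h_j$ satisfies the assumptions of Lemma \ref{lm:eq}(c) at site $j$. If $\xi\in\hO$ is good and $j\notin S(\xi)$, then $(h_j)_\xi=0$. Finally,
\[
\cE(h_j)\le(1+C\eta)\Lambda/n.
\]
\end{lemma}

\begin{proof}
Let $\xi\in\Omega\cup\hO$ be good. Let $S_0=S(\xi)\setminus\{j\}$, or any admissible set if this is empty. By (\ref{good}), we have $\langle u_{Sj},\xi-\rho_c\rangle\ge\xi_j-2\sigma$ for all $S$, while $\langle u_{S_0j},\xi-\rho_c\rangle\le\xi_j+\sigma$. There are at most $n^K$ sets $S$, so
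\[
|N_j(\xi)-\xi_j|\le C\sigma n^\alpha\ln n=o(\eta D).
\]
Adding a particle changes $N_j$ by at most $1$. The first two claims follow.

Now let $\xi\in\hO$ be good, and let $(p_S)$ be the probability vector proportional to the terms of the sum defining $N_j(\xi)$. Then
\[
N_j(\xi+\delta_k)-N_j(\xi)=-\sigma\ln\sum_Sp_Se^{-u_{Sj}(k)/\sigma}.
\]
The partial derivative of the right-hand side in the variable $u_{Sj}(k)\in[0,1]$ lies in $[0,e^{1/\sigma}p_S]$. By Minkowski's inequality, $\sqrt{\cD((N_j)_\xi)}\le e^{1/\sigma}\sum_Sp_S\sqrt{c_S}$. Since $p_S\le e^3(c_{S_0}/c_S)^{n^\alpha}$, the total weight of the sets with $c_S\ge(1+\eta)c_{S_0}$ decays faster than any power of $n$. By (\ref{network}) and the mean value theorem,
\[
\cD((h_j)_\xi)\le(1+C\eta)\frac{H'(z)^2}{D^2}\sum_{i\in S_0}\frac1{R_{ij}}\qquad\text{for some $z$ with }|zD-\xi_j|\le\frac{\eta D}2.
\]
If $H'(z)\ne0$, then $\xi$ has a pile at $j$ and at least one other pile. If $S(\xi)=\{i,j\}$, the bound is at most $(1+C\eta)A_{ij}(\xi)^2/R_{ij}$ by (\ref{slope}). By Lemma \ref{lm:cost}, these configurations contribute at most $(1+C\eta)\Lambda/n$ to $\cE(h_j)$. By Lemma \ref{lm:eq}(b) and (\ref{exch}), the good $\xi$ with three or more piles contribute at most
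\[
\frac C{n^2}\cdot\frac{n^{2-b-6\alpha}}{n^2}\sum_{i\ne j}\frac1{R_{ij}}\le Cn^{-6\alpha}\frac\Lambda n.
\]
The bad $\xi$ contribute at most $Cn^{1-9b}\le\eta\Lambda/n$.
\end{proof}

This energy is nearly the smallest possible. The gradient of $h_j$ must therefore be close to the flow used in (\ref{telescope}), and this gives an approximate intertwining between $\bX$ and $\bY$.

\begin{proposition}[Approximate intertwining]\label{pr:inter}
Let $F$ map $\Omega$ to the probability vectors on $[n]$, equipped with the $\ell^1$ norm, and set $\Pi_j:=n\pi(h_jF)$. Then
\[
\frac1n\sum_j\Big\|n\pi(h_j\cL F)-\sum_{i\ne j}\frac\theta{R_{ij}}(\Pi_i-\Pi_j)\Big\|\le C\sqrt{\eta\Lambda\cE(F)}+C\Lambda n^{-\alpha/2}.
\]
\end{proposition}

\begin{proof}
Let $J_j(\xi):=\sum_{i\ne j}A_{ij}(\xi)u_{ij}$. By (\ref{network}) and (\ref{telescope}), for any scalar or vector-valued $f$,
\begin{equation}\label{flow}
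\sum_\xi\pi(\xi)\cD(J_j(\xi),f_\xi)=\frac1n\sum_{i\ne j}\frac\theta{R_{ij}}(f_j^i-f_i^j).
\end{equation}
Take $f=h_j$. This function equals $\mathbf1_{(i=j)}$ on the good part of $\Omega_i$. By Lemma \ref{lm:eq}, $f_j^i\ge1-Cn^{-\alpha}$ and $f_i^j\le Cn^{-\alpha}$, so (\ref{flow}) is at least $(1-C\eta)\Lambda/n$. By Cauchy--Schwarz, $\cD(J_j)\le A\sum_{i\ne j}A_{ij}/R_{ij}$, so Lemma \ref{lm:cost} gives $\sum_\xi\pi(\xi)\cD(J_j(\xi))\le(1+C\eta)\Lambda/n$. Expanding the square and using Lemma \ref{lm:proxy}, we obtain
\[
\sum_\xi\pi(\xi)e_j(\xi)^2\le\frac{C\eta\Lambda}n,\qquad\text{where}\quad e_j(\xi):=\sqrt{\cD((h_j)_\xi-J_j(\xi))}.
\]
For good $\xi$, the function $(h_j)_\xi$ vanishes unless $j$ is one of the at most $K$ piles. Hence
\[
\Big(\sum_je_j\Big)^2\le2K\sum_je_j^2+4A\sum_{i\ne j}\frac{A_{ij}}{R_{ij}}\mathbf1_{(\xi_j\le\ell)}.
\]
We have $A\le C/n$ and $\sum_\xi\pi(\xi)A_{ij}(\xi)\mathbf1_{(\xi_j\le\ell)}\le(\ell+1)\theta/n$. For bad $\xi$, we use $e_j^2\le Cn$ and Lemma \ref{lm:eq}(b). Altogether, $\sum_\xi\pi(\xi)(\sum_je_j(\xi))^2\le C\eta\Lambda$. By (\ref{dirichlet}), (\ref{flow}) and Cauchy--Schwarz,
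\[
\sum_j\Big\|\pi(h_j\cL F)-\frac1n\sum_{i\ne j}\frac\theta{R_{ij}}(F_i^j-F_j^i)\Big\|\le\sum_\xi\pi(\xi)\sum_je_j(\xi)\sqrt{\cD(F_\xi)}\le C\sqrt{\eta\Lambda\cE(F)}.
\]
By Lemma \ref{lm:end}, replacing each $F_j^i$ with $\bar F_j$ costs at most $C\Lambda(n^{-\alpha/2}+\sqrt{nR\,\cE(F)})$. This is of the required form, because $nR\Lambda\le Cn^{1-b}\ln n\le\eta$. Finally, $\|\bar F_j-\Pi_j\|\le Cn^{-\alpha}$ by Lemma \ref{lm:eq}(c).
\end{proof}

\subsection{Convergence in total variation}

\begin{proof}[Proof of Theorem \ref{th:profile}]
Let $P_t=e^{t\cL}$, and let $Q_t$ be the transition matrix of $\bY$. Fix $T>0$. All estimates below are uniform in $t\le T\tau$.

\emph{Position of the condensate.} Let $F_0(x)$ be the uniform law on the highest sites of $x$, and set $F_t:=P_tF_0$. Probability vectors satisfy $\|a-a'\|_1\le2\|\sqrt a-\sqrt{a'}\|_2$. Writing $F_{t,k}$ for the coordinates of $F_t$, we deduce that
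\[
\cE(F_t)\le4\sum_k\cE\left(\sqrt{F_{t,k}}\right)\le-\frac{\mathrm d}{\mathrm dt}\sum_k\pi(F_{t,k}\ln F_{t,k}).
\]
The last sum lies in $[-\ln n,0]$, so $\int_0^\infty\cE(F_t)\dd t\le\ln n$.

Set $\Pi_j(t)=n\pi(h_jF_t)$. By Lemma \ref{lm:eq}(c), $\Pi_j(t)=\pi_j(F_t)+o(1)$ and $\Pi_j(0)=\delta_j+o(1)$ in $\ell^1$. Proposition \ref{pr:inter} says that $\Pi(t)$ solves the backward equation of $\bY$ up to an error. Since $Q_t$ is doubly stochastic, it contracts the norm $\frac1n\sum_j\|\cdot\|$ in which this error is measured. Duhamel's formula and Lemma \ref{lm:trans} give
\begin{align*}
\frac1n\sum_j\|\pi_j(F_t)-Q_t(j,\cdot)\|&\le o(1)+C\int_0^{T\tau}\left(\sqrt{\eta\Lambda\cE(F_s)}+\Lambda n^{-\alpha/2}\right)\dd s\\
&\le o(1)+C\sqrt{T\eta}\,\ln n+CTn^{-\alpha/2}\ln n.
\end{align*}
This tends to $0$. By transitivity, the summands on the left are all equal, so
\begin{equation}\label{position}
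\max_j\|\pi_j(F_t)-Q_t(j,\cdot)\|=o(1).
\end{equation}

\emph{Stability.} We have $\Lambda t_0\le Cn^{2-b}\ln^3n\to0$, so $Q_s(j,j)=1-o(1)$ for $s\le t_0$. By stationarity, the density of $\pi_jP_s$ with respect to $\pi$ is at most the maximal density of $\pi_j$, which is at most $2n$. In particular, $\pi_jP_s\le\pi_j$ on the support of $\pi_j$. By Lemma \ref{lm:eq}(c), the configurations in which $j$ ties for the highest site have $\pi$-mass $o(1/n)$. Thus (\ref{position}) shows that $\pi_jP_s$ gives mass $1-o(1)$ to the support of $\pi_j$. Consequently,
\begin{equation}\label{stable}
\max_j\sup_{s\le t_0}\|\pi_jP_s-\pi_j\|_{\textsc{tv}}=o(1).
\end{equation}
Together with Theorem \ref{th:fast}, this shows that from any initial law, the law of $X(t_0)$ is within $o(1)$ of a mixture of the $\pi_i$.

\emph{The full configuration.} For $t\ge t_0$, apply the last statement to the initial law $\pi_jP_{t-t_0}$. Then $\pi_jP_t$ is within $o(1)$ of a mixture of the $\pi_i$. Since $\pi_i(F_0)=\delta_i$, the weights are identified by (\ref{position}), and we get
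\begin{equation}\label{full}
\max_j\Big\|\pi_jP_t-\sum_iQ_t(j,i)\pi_i\Big\|_{\textsc{tv}}=o(1).
\end{equation}
For $t\le t_0$, the same follows from (\ref{stable}). The $\pi_i$ have disjoint supports, and their average is within $o(1)$ of $\pi$. Hence (\ref{full}) gives $\|\pi_jP_t-\pi\|_{\textsc{tv}}=\dist_\bY(t)+o(1)$, and therefore $\dist_\bX(t)\ge\dist_\bY(t)-o(1)$.

Conversely, for $t\ge t_0$, convexity and $\Lambda t_0\to0$ give
\[
\dist_\bX(t)\le\max_j\|\pi_jP_{t-t_0}-\pi\|_{\textsc{tv}}+o(1)=\dist_\bY(t-t_0)+o(1)=\dist_\bY(t)+o(1).
\]
For $t\le t_0$, the same bound holds because $\dist_\bY(t)=1-o(1)$. This proves the theorem on $[0,T\tau]$. After time $T\tau$, both distances are at most $e^{-T}+o(1)$ by monotonicity, and $T$ is arbitrary.
\end{proof}

\end{document}
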